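\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Fn}{\operatorname{Fn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cc}{\mathfrak c}

\title{Perfectly normal Toronto spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{Toronto space} is a non-discrete Hausdorff space of size $\omega_1$ all of whose uncountable subspaces are homeomorphic. We show it consistent, with $\cc$ arbitrarily large, that for every $\theta<\cc$ there is a perfectly normal scattered space of rank $\theta$ whose subspaces are classified up to homeomorphism by their rank and the size of their last level. This gives perfectly normal Toronto spaces, and their analogues in every uncountable cardinality below $\cc$. We also prove that under $PFA$ there is no Toronto space, regular or not.
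\end{abstract}

\maketitle

\section{Introduction}

All spaces are Hausdorff. We write $X^{(\alpha)}$ for the $\alpha^{th}$ Cantor--Bendixson derivative of $X$, and $L_\alpha(X)=X^{(\alpha)}\setminus X^{(\alpha+1)}$ for its $\alpha^{th}$ \emph{level}. The \emph{rank} $r(X)$ of a scattered space is the first $\alpha$ with $X^{(\alpha)}=\emptyset$. Call scattered spaces $A$ and $B$ \emph{similar} if $|L_\alpha(A)|=|L_\alpha(B)|$ for all $\alpha$. In a hereditarily separable scattered space all levels are countable, and every nonempty level other than a last one is infinite. Two such spaces are therefore similar iff they have the same rank and, when that rank is a successor, equally many points on the last level.

Stepr\=ans' Toronto problem \cite{S} asks for a \emph{Toronto space}: a non-discrete space of size $\omega_1$ which is homeomorphic to all its uncountable subspaces. Such a space is hereditarily separable and scattered of rank $\omega_1$, and its existence implies $2^\omega=2^{\omega_1}$. A regular one would be an $S$-space, so a theorem of Todor\v cevi\'c \cite{T} excludes regular Toronto spaces under $PFA$. See \cite{GM} and Brian \cite{B} for background. These facts leave two questions about separation. Can a Toronto space be regular? Does $PFA$ exclude the non-regular ones as well? The $S$-space theorem does not answer the second question, since hereditarily separable scattered Hausdorff spaces of rank $\omega_1$ exist in $ZFC$.

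A scattered space of rank $\alpha$ is \emph{$\alpha$-Toronto} if all its subspaces of rank $\alpha$ are homeomorphic. Gruenhage and Moore \cite{GM} constructed countable examples for $\alpha\le\omega$, and consistently for all $\alpha<\omega_1$. They left open the existence of an $\omega_1$-Toronto space with countable levels.

Our main result (Theorem 4.1) is that it is consistent, with $\cc$ arbitrarily large, that \emph{for every $\theta<\cc$ there is a perfectly normal, zero-dimensional, hereditarily separable scattered space of rank $\theta$ in which any two similar subspaces are homeomorphic}. Thus the two invariants by which Mazurkiewicz and Sierpi\'nski classified the countable compact spaces can classify \emph{all} subspaces of an uncountable space. It follows that there are perfectly normal $\alpha$-Toronto spaces with countable levels for all $\alpha<\cc$. It also follows that for each uncountable $\kappa<\cc$, regular or singular, some non-discrete perfectly normal space of size $\kappa$ is homeomorphic to all its subspaces of size $\kappa$. The model can be a Cohen extension, or a model of Martin's Axiom for posets with property $K$.

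In the other direction, we prove (Theorem 5.4) that \emph{$PFA$ implies that there is no Toronto space at all}. So both questions above have positive answers, and $2^\omega=2^{\omega_1}$ does not suffice for a Toronto space.

As in \cite[Section 4]{GM} for filters and in \cite{SS} for graphs, we add isomorphisms one at a time by finite conditions. Here the topology is refined at each step to make the new map a homeomorphism. The difficulty is regularity: a homeomorphism onto a subspace produces relatively clopen sets, which must be extended to the whole space coherently with all the other homeomorphisms. We handle this by placing our space in a growing ambient space, and using only homeomorphisms between \emph{open} subsets of the latter.

Section 2 enlarges the ambient space so that similar subspaces come to have similar boundaries. Section 3 adds one homeomorphism, and Section 4 carries out the iteration. Section 5, which is independent of these, contains the $PFA$ result. In Section 6 we show that the bound $\cc$ is sharp.

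\section{Twin points}

Forcing notation is that of \cite{Ku}. In a forcing extension, a ground model space carries the topology generated by its old open sets, unless we say otherwise. Maps are applied to tuples $z=(z_k)_{k<n}$ coordinatewise.

A space $Z$ is \emph{strongly HS} if all its finite powers are hereditarily separable. Call a sequence $(z^i,U^i)_{i<\omega_1}$, where $U^i$ is an open neighborhood of $z^i$ in $Z^n$, \emph{bad} if $z^i\notin U^j$ whenever $i<j$. Recall that $Z^n$ is hereditarily separable iff it has no bad sequence. A bad sequence stays bad if we shrink the $U^i$ or pass to an uncountable subsequence. The first lemma is well known (cf.\ \cite{KT}).

\begin{lemma}
A strongly HS space remains so after forcing with a poset having property $K$.
\end{lemma}

\begin{proof}
Below a condition forcing a sequence to be bad, choose $p_i$ deciding its $i^{th}$ point $z^i$ and an old open $U^i\ni z^i$ inside its $i^{th}$ neighborhood. Uncountably many $p_i$ are pairwise compatible. Among their indices there are $i<j$ with $z^i\in U^j$, a contradiction.
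\end{proof}

Say that $z\in Z^n$ is a \emph{full limit} of $S\subset Z^n$ if, for every neighborhood $U$ of $z$ and finite $F\subset Z$, some $s\in S\cap U$ has no coordinate in $F$. For $n=1$ this means that $z$ is an accumulation point of $S$.

A \emph{system} is a pair $(Z,\Gamma)$, where $Z$ is a nonempty zero-dimensional strongly HS space, and $\Gamma$ is a set of homeomorphisms between open subsets of $Z$ which contains the identity and is closed under inverses and composition of partial maps.

Fix a system $(Z,\Gamma)$, a closed set $K\subset Z$, and an infinite ordinal $I$. (The set $K$ serves only to obtain perfect normality.) Let $Y=Z\times I$, and let $\pi:Y\to Z$ be the projection. We think of $(z,a)$ as a twin of $z$, and call $a$ its \emph{index}. As a set, $Z$ is identified with $Z\times\{0\}$. Let $\Gamma$ act on $Y$ by $g(z,a)=(gz,a)$.

Let $Q$ consist of those $p\in\Fn(Y\times\omega,2)$ which take the value $0$ at every $(y,2m)\in\dom p$ with $\pi y\in K$. This poset is equivalent to $\Fn(|Y|,2)$, and a generic filter $G$ gives a function $c:Y\to2^\omega$. In $V[G]$, give $Y$ the topology generated by the sets $\pi^{-1}[U]$, for $U$ open in $Z$, together with
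$$W(g,m,\epsilon)=\{y\in Y:\pi y\in\dom g,\ c(gy)(m)=\epsilon\}\qquad(g\in\Gamma,\ m<\omega,\ \epsilon<2).$$

\begin{lemma}
The following hold in $V[G]$.
\begin{enumerate}
\item[(a)] $(Y,\Gamma)$ is a system, and $K\times I$ is a zero-set in $Y$.
\item[(b)] Let $z\in Y^n$, and let $S\subset Y^n$ be in $V$. Suppose that for every neighborhood $U$ of $\pi z$, finite $F\subset Y$, and finite $H\subset\Gamma$, there is $s\in S$ such that $\pi s\in U$, no coordinate of $s$ is in $F$, and no $h\in H$ maps $s_k$ to $s_l$ when $z_k$ and $z_l$ have different indices. Then $z$ is a full limit of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $c$ is continuous. By genericity it is one-to-one, and $K\times I$ is exactly the set on which all its even digits vanish. So $Y$ is Hausdorff and $K\times I$ is a zero-set. Since $g^{-1}[W(h,m,\epsilon)]=W(hg,m,\epsilon)$, members of $\Gamma$ act as homeomorphisms between open subsets of $Y$. If $N\subset\dom g$ is clopen in $Z$, the complement of $\pi^{-1}[N]\cap W(g,m,\epsilon)$ is the open set $\pi^{-1}[Z\setminus N]\cup W(g,m,1-\epsilon)$. Thus $Y$ is zero-dimensional.

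A basic neighborhood of $z\in Y^n$ is given by an integer $m$, finite sets $H_k\subset\Gamma$, and old open sets $U_k\ni\pi z_k$ contained in the domain of each member of $H_k$. It consists of the tuples $s$ such that
$$\pi s_k\in U_k\quad\text{and}\quad c(gs_k)\restriction m=c(gz_k)\restriction m\qquad(k<n,\ g\in H_k).$$
Given such data and a condition $p$, we \emph{normalize} them as follows. Increase $m$ and extend $p$ so that $\dom p=E\times m$, where the finite set $E$ contains every $z_k$ and every $gz_k$, $g\in H_k$. For $e\in E$ choose an old open $N_e\ni\pi e$ so that $N_e\cap N_{e'}=\emptyset$ if $\pi e\ne\pi e'$, and $N_e\cap K=\emptyset$ if $\pi e\notin K$. Then shrink the $U_k$ so that $g[U_k]\subset N_{gz_k}$ for $g\in H_k$. Observe that the definition of $Q$ allows any point of $\pi^{-1}[N_e]$ to be given the $m$ digits which $p$ gives to $e$.

To prove (b), take normalized data and a finite $F\subset Y$. Enlarge $F$ to contain $g^{-1}[E]$ for all $g\in\bigcup_kH_k$, and put $H=\{h^{-1}g:g,h\in\bigcup_kH_k\}$. Take $s$ from the hypothesis, with $U=\prod_kU_k$. None of the points $gs_k$, $g\in H_k$, lies in $E$. Suppose $gs_k=hs_l$ with $g\in H_k$ and $h\in H_l$. Then $z_k$ and $z_l$ have the same index, and $N_{gz_k}$ meets $N_{hz_l}$, so $gz_k=hz_l$. Hence we can extend $p$ by giving each $gs_k$ the digits of $gz_k$. This forces $s$ into the given neighborhood, and (b) follows by density.

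It remains to see that $Y$ is strongly HS. Suppose some condition forces a sequence in $Y^n$ to be bad. Below it choose $p_i$ deciding the $i^{th}$ point $z^i$ and the data for a basic neighborhood inside the $i^{th}$ open set, and normalize. We mark the data by superscripts $i$. By the $\Delta$-system lemma we may assume that $m$ is constant, that $E^i=\{e^i_t:t<d\}$ without repetitions, that $z^i_k=e^i_{t_k}$ with $t_k$ independent of $i$, that the digits which $p_i$ gives to $e^i_t$ are independent of $i$, and that
\begin{enumerate}
\item[($*$)] if $e^i_t$ and $e^{i'}_u$ have the same index for some $i,i'$, then $e^j_t$ and $e^j_u$ have the same index for all $j$.
\end{enumerate}
As $Z^d$ has no bad sequence, there are $i<j$ with $\pi e^i_t\in N^j_{e^j_t}$ for all $t$ and $\pi z^i_k\in U^j_k$ for all $k$. Let $C_t$ be the set of points of $\pi^{-1}[N^j_{e^j_t}]$ having the index of $e^i_t$ or of $e^j_t$. By ($*$) the $C_t$ are pairwise disjoint. Moreover $C_t$ contains $e^i_t$, $e^j_t$, and every point $gz^i_k$ for which $g\in H^j_k$ and $gz^j_k=e^j_t$. Give these finitely many points of $C_t$ the digits of $e^j_t$. This defines a common extension of $p_i$ and $p_j$ which forces $z^i$ into the $j^{th}$ neighborhood, a contradiction.
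\end{proof}

Let $A$ be a scattered subspace of some space. For a point $z$ of that space, let $\rho_A(z)$ be the least $\beta$ such that $z$ is not an accumulation point of $L_\beta(A)$. Since $L_\beta(A)$ accumulates at every point of every later level, $\{z:\rho_A(z)>\beta\}$ is exactly the set of accumulation points of $L_\beta(A)$. In particular it is closed. Also $\rho_A=\beta$ on $L_\beta(A)$.

Say that $A$ is \emph{$\mu$-padded} if, for each $\beta<r(A)$, the set $\{z\notin A:\rho_A(z)=\beta\}$ can be partitioned into countably infinite sets $D_{\beta,\nu}(A)$, $\nu<\mu$, each of which accumulates at every $z$ with $\rho_A(z)\ge\beta$.

\begin{lemma}
Suppose $\mu=|I|\ge|Z|$, and let $A\in V$ be a scattered subspace of $Z$. Then, as a subspace of $Y$, $A$ has the same levels as before and is $\mu$-padded.
\end{lemma}

\begin{proof}
Let $S\subset Z$ be in $V$. By Lemma 2.2(b) and the continuity of $\pi$, $S$ accumulates at $y$ in $Y$ iff it accumulates at $\pi y$ in $Z$. By induction, the derivatives of $A$ are unchanged, and $\rho_A(y)$ computed in $Y$ equals $\rho_A(\pi y)$ computed in $Z$.

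Fix $\beta<r(A)$. In $V$, take a countable dense subset $E$ of $\{z\in Z:\rho_A(z)=\beta\}$. The closure of $E$ contains $L_\beta(A)$, so it contains every $z$ with $\rho_A(z)\ge\beta$. Partition $I\setminus\{0\}$, also in $V$, into countably infinite sets $J_\nu$, $\nu<\mu$. By Lemma 2.2(b), $E\times J_\nu$ accumulates at every $y\in Y$ with $\rho_A(y)\ge\beta$. At most $\mu$ points of $\{y\notin A:\rho_A(y)=\beta\}$ lie outside these sets. Distribute them by adding at most one to each $E\times J_\nu$.
\end{proof}

\section{The generic homeomorphism}

Throughout this section $(Z,\Gamma)$ is a system with topology $\tau$, $\mu=|Z|$ is infinite, and $A,B\subset Z$ are nonempty, similar, $\mu$-padded scattered subspaces of rank $\alpha$.

The open set $O_A=\{z:\rho_A(z)<\alpha\}$ is partitioned into the countable \emph{blocks} $L_\beta(A)$ and $D_{\beta,\nu}(A)$, and likewise for $O_B$. Corresponding blocks have the same size. Call $(u,v)\in O_A\times O_B$ \emph{matched} if $u$ and $v$ lie in corresponding blocks.

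\begin{lemma}
If $(u,v)$ is matched, then $u$ has a neighborhood $N$ such that, for each $u'\in N\setminus\{u\}$, the set $\{v':(u',v')\text{ is matched}\}$ accumulates at $v$. The same holds with the two sides interchanged.
\end{lemma}

\begin{proof}
Let $\beta=\rho_A(u)=\rho_B(v)$. Choose an open $N\ni u$ with $N\cap L_\beta(A)\subset\{u\}$. Then $\rho_A\le\beta$ on $N$. So each $u'\in N\setminus\{u\}$ lies in some $L_\gamma(A)$ with $\gamma<\beta$, or in some $D_{\gamma,\nu}(A)$ with $\gamma\le\beta$. In either case the corresponding block for $B$ accumulates at $v$.
\end{proof}

Let $P$ be the poset of finite one-to-one functions consisting of matched pairs. It is the finite support product of $\mu$ countable atomless posets and at most one finite poset. So it has property $K$ and is equivalent to $\Fn(\mu,2)$. A generic filter $G$ gives a bijection $f:O_A\to O_B$ with $f[A]=B$.

A \emph{word} is a finite string of letters, each a member of $\Gamma$ or one of the symbols $f,f^{-1}$. In $V[G]$ a word defines a partial map by composition. Let $\Gamma'$ be the set of these maps, and let $\tau'\supset\tau$ be generated by the sets $w^{-1}[U]$, where $w\in\Gamma'$ and $U\in\tau$.

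A basic $\tau'$-open subset $[T]$ of $Z^n$ is described by a finite set $T\in V$ of triples $(k,w,U)$, each expressing the requirement that $w(s_k)$ be defined and lie in $U$. Say that $p\in P$ \emph{puts $s$ in $T$} if all these requirements hold when the letter $f$ is read as $p$. Thus $s\in[T]$ iff some $p\in G$ puts $s$ in $T$.

\begin{lemma}
Suppose $p$ puts $z$ in $T$. Then there are a finite set $E$, containing $\dom p$, $\ran p$ and the coordinates of $z$, and $\tau$-open sets $N_e\ni e$ for $e\in E$, with the following property. If $s\in\prod_{k<n}N_{z_k}$, and $q\in P$ satisfies
$$p\subset q\subset\bigcup_{e\in\dom p}N_e\times N_{p(e)},$$
then some extension of $q$ puts $s$ in $T$.
\end{lemma}

\begin{proof}
Let $E$ consist of $\dom p$, $\ran p$, the $z_k$, and all points visited in evaluating $w$ at $z_k$ by means of $p$, for $(k,w,U)\in T$. Let $\ell$ be the sum of the lengths of the words, taken over all triples in $T$.

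Choose pairwise disjoint $\tau$-open sets $N^\ell_e\ni e$ such that $N^\ell_{w(z_k)}\subset U$ for $(k,w,U)\in T$. Take them so small that, for $e\in\dom p$, the sets $N^\ell_e$ and $N^\ell_{p(e)}$ witness the two halves of Lemma 3.1 for the pair $(e,p(e))$. Working downwards, choose for $m<\ell$ open sets $N^m_e$ with $e\in N^m_e\subset N^{m+1}_e$ such that
$$N^m_e\subset\dom g\quad\text{and}\quad g[N^m_e]\subset N^{m+1}_{g(e)}$$
whenever the letter $g\in\Gamma$ occurs in $T$ and $g(e)$ is defined and in $E$. Put $N_e=N^0_e$.

Given $s$ and $q$, go through the triples $(k,w,U)$ in turn, evaluating $w$ at $s_k$ one letter at a time and extending $q$ when necessary. After $m$ letters in all, we maintain that
\begin{enumerate}
\item[(i)] $p\subset q\subset\bigcup_{e\in\dom p}N^m_e\times N^m_{p(e)}$;
\item[(ii)] the current point $u$ is in $N^m_e$, where $e$ is the corresponding point in the evaluation at $z_k$.
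\end{enumerate}
Condition (ii) holds at the start of each word, and a letter from $\Gamma$ preserves both conditions. Suppose the next letter is $f$, so that $e\in\dom p$. If $u\in\dom q$, then $q(u)\in N^m_{p(e)}$ by (i) and disjointness. Otherwise $u\ne e$, and Lemma 3.1 gives $v\in N^m_{p(e)}\setminus\ran q$ with $(u,v)$ matched; add $(u,v)$ to $q$. The letter $f^{-1}$ is symmetric. The evaluation of $w$ ends in $N^\ell_{w(z_k)}\subset U$, as required.
\end{proof}

\begin{theorem}
In $V[G]$, $(Z,\Gamma')$ with the topology $\tau'$ is a system. If $S\subset Z^n$ is in $V$, then every full limit of $S$ for $\tau$ is a full limit of $S$ for $\tau'$.
\end{theorem}

\begin{proof}
By the definition of $\tau'$, members of $\Gamma'$ are homeomorphisms between $\tau'$-open sets. Let $\tau''$ be generated by the $\tau'$-clopen sets, so that $\tau\subset\tau''\subset\tau'$. If $g$ is a letter, $W$ is $\tau'$-clopen, and $N\subset\dom g$ is $\tau$-clopen, then $N\cap g^{-1}[W]$ is $\tau'$-clopen. Such sets $N$ cover $\dom g$, because $\dom g$ is $\tau$-open. Hence preimages of $\tau''$-open sets under letters, and so under words, are $\tau''$-open. Thus $\tau''=\tau'$, i.e., $\tau'$ is zero-dimensional.

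Let $z$ be a full limit of $S$ for $\tau$, let $p$ put $z$ in $T$, and let $F\subset Z$ be finite. Apply Lemma 3.2 with $q=p$ and some $s\in S\cap\prod_kN_{z_k}$ having no coordinate in $F$. By density, $z$ is a full limit of $S$ for $\tau'$.

Finally, suppose a condition forces that some sequence in $Z^n$ is bad for $\tau'$. Below it choose $p_i$ which decides the $i^{th}$ point $z^i$, puts $z^i$ in $T^i$, and forces $[T^i]$ to lie inside the $i^{th}$ neighborhood. Let $E^i$ and $N^i_e$ be given by Lemma 3.2. We may assume that the $p_i$ are pairwise compatible, that $E^i=\{e^i_t:t<d\}$, and that $e^i_t\mapsto e^j_t$ carries $p_i$ to $p_j$ and $z^i$ to $z^j$. Since $(Z,\tau)$ is strongly HS, there are $i<j$ with $e^i_t\in N^j_{e^j_t}$ for all $t$. Apply Lemma 3.2 for $p_j$, $z^j$ and $T^j$, with $q=p_i\cup p_j$ and $s=z^i$. We obtain an extension of $p_i\cup p_j$ which puts $z^i$ in $T^j$, a contradiction.
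\end{proof}

\section{The consistent space}

We can now prove the main result.

\begin{theorem}
Let $\lambda=\lambda^{<\lambda}>\omega_1$. Force with a finite support iteration of length $\lambda$ whose $\xi^{th}$ iterand is $\Fn(\xi\times\omega,2)*\dot R_\xi$, where $\dot R_\xi$ is forced to have property $K$ and size less than $\lambda$. In the extension $\cc=\lambda$, and for every $\theta<\cc$ there is a space $X$ such that:
\begin{enumerate}
\item[(i)] $X$ is scattered of rank $\theta$;
\item[(ii)] $X$ is zero-dimensional, perfectly normal and strongly HS;
\item[(iii)] any two similar subspaces of $X$ are homeomorphic.
\end{enumerate}
\end{theorem}

Trivial $\dot R_\xi$ give the extension by $\lambda$ Cohen reals. The usual bookkeeping gives instead Martin's Axiom for posets with property $K$.

Write $P_\xi$ for the first $\xi$ steps, and $V_\xi$ for the corresponding model. We use the standard facts that $V_\eta$ is a property $K$ extension of $V_\xi$ for $\xi<\eta\le\lambda$, that every bounded subset of $\lambda$ in $V_\lambda$ lies in an earlier $V_\xi$, and that $2^\kappa=\lambda$ in $V_\lambda$ for $\omega\le\kappa<\lambda$. The theorem is trivial for $\theta\le1$, so fix $2\le\theta<\lambda$ and let $X=\theta\times\omega$.

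We begin with a familiar kind of generic $S$-space (see \cite{R}).

\begin{lemma}
After forcing with $\Fn(|X|,2)$, there is a zero-dimensional strongly HS topology on $X$ with $L_\beta(X)=\{\beta\}\times\omega$ for all $\beta<\theta$.
\end{lemma}

\begin{proof}
Let $h(x)$ be the first coordinate of $x$, let $D=\{(x,y):h(x)<h(y)\}$, and add $b:D\to2$ by finite conditions. Use as a subbase the sets $W_y=\{y\}\cup\{x:b(x,y)=1\}$ and their complements. These separate points. A finite $E\subset X$ determines a basic neighborhood of $x$, consisting of the points which lie in the same $W_u$, $u\in E$, as $x$ does.

The set $W_y$ isolates $y$ in $\{x:h(x)\ge h(y)\}$. If $\beta<h(y)$, then a point of $\{\beta\}\times\omega$ which is outside $E$ and not yet mentioned by a condition can be forced into the neighborhood of $y$ determined by $E$. So the levels are as stated.

Suppose a bad sequence is forced. Choose $p_i$ deciding its $i^{th}$ point $z^i$ and a finite set $E^i$ which determines, in each coordinate, a neighborhood inside the $i^{th}$ open set. We may assume that $E^i=\{e^i_t:t<d\}$ contains the coordinates of $z^i$, that $\dom p_i=D\cap(E^i)^2$, that the $E^i$ form a $\Delta$-system, and that $e^i_t\mapsto e^j_t$ fixes the root and carries $p_i,z^i$ to $p_j,z^j$. As $h$ is countable-to-one, we may also assume that $h(e^i_t)$ is strictly increasing in $i$ for each position $t$ outside the root.

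Fix $i<j$. We extend $p_i\cup p_j$ to force
$$e^i_t\in W_{e^j_u}\iff e^j_t\in W_{e^j_u}\qquad(t,u<d).$$
This is already forced if $t$ or $u$ is a root position. Otherwise $(e^i_t,e^j_u)$ is not in the domain of $p_i\cup p_j$. If the right side holds, then $h(e^i_t)<h(e^j_t)\le h(e^j_u)$, and we give the pair the value $1$. If it fails, we give the pair the value $0$, provided it lies in $D$. Now $z^i$ is forced into the $j^{th}$ neighborhood, a contradiction.
\end{proof}

Next we describe the recursion. Let $\sigma=\max(\theta,\omega)+1$. For $\sigma\le\eta\le\lambda$, let $Z_\eta$ be the set of those points of
$$X\times\prod_{\sigma\le\xi<\eta}\xi$$
which have a nonzero $\xi^{th}$ entry for only finitely many $\xi$. The set of these $\xi$ is the \emph{support} of the point. Thus $Z_\sigma=X$, $Z_{\xi+1}=Z_\xi\times\xi$, and $|Z_\xi|\le|\xi|$. For $\xi\le\eta$ let $\pi_\xi:Z_\eta\to Z_\xi$ be the projection, and regard $Z_\xi$ as a subset of $Z_\eta$ by appending zeros. This inclusion will not be a topological embedding, since the topology gets finer.

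We define a topology on $Z_\eta$ and a set $\Gamma_\eta$. The recursion is carried out with names, so the construction up to and including stage $\eta$ belongs to $V_\eta$. For $\sigma\le\xi\le\eta$ we require:
\begin{enumerate}
\item[(1)] $(Z_\eta,\Gamma_\eta)$ is a system in $V_\eta$.
\item[(2)] $\pi_\xi:Z_\eta\to Z_\xi$ is continuous. Each $g\in\Gamma_\xi$, made to act on $Z_\eta$ by leaving the entries in $[\xi,\eta)$ unchanged, belongs to $\Gamma_\eta$.
\item[(3)] Suppose $S\subset Z_\xi^n$ is in $V_\xi$, $z\in Z_\eta^n$, and the points $z_k$ all agree on $[\xi,\eta)$. If $\pi_\xi z$ is a full limit of $S$ in $Z_\xi$, then $z$ is a full limit of $S$ in $Z_\eta$.
\end{enumerate}
From (2) and (3) we get:
\begin{enumerate}
\item[(4)] A subset of $X$ lying in $V_\xi$ has the same accumulation points in $X$, and hence the same levels, at every stage $\eta\ge\xi$.
\end{enumerate}

At stage $\sigma$ use Lemma 4.2, and let $\Gamma_\sigma$ contain only the identity. Fix bookkeeping which presents, at each stage $\xi\in[\sigma,\lambda)$, a triple $(A,B,C)\in V_\xi$ of subsets of $X$, so that every such triple in $V_\lambda$ is presented at some stage.

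To pass from $\xi$ to $\xi+1$, consider the triple presented. Unless $A$ and $B$ are nonempty and similar, replace both by $X$. Apply Section 2 to $(Z_\xi,\Gamma_\xi)$, with $I=\xi$ and with $K$ the closure of $C$ in $Z_\xi$. By Lemma 2.3 we can then apply Section 3 to $A$ and $B$. This gives $(Z_{\xi+1},\Gamma_{\xi+1})$. The two forcings together are equivalent to $\Fn(\xi\times\omega,2)$, so the first part of the iterand supplies the generics, and by Lemma 2.1 we still have a system after forcing with $R_\xi$. Condition (2) is clear. Condition (3) follows from the induction hypothesis, the case of Lemma 2.2(b) in which all indices are equal, and Theorem 3.3.

If $\eta$ is a limit, take as a base for $Z_\eta$ the sets $\pi_\xi^{-1}[U]$, with $\xi<\eta$ and $U$ open in $Z_\xi$. Let $\Gamma_\eta$ be the union of the earlier $\Gamma_\xi$, acting as in (2). Conditions (2) and (3) follow at once, as does all of (1) except strong hereditary separability.

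That remaining point needs an argument, because (3) says nothing about tuples whose coordinates disagree on $[\xi,\eta)$. We will split such a tuple into parts to which (3) applies, and use the twins added at a suitable stage to treat the parts independently.

\begin{lemma}
If $\eta$ is a limit and {\rm(1)--(3)} hold at all earlier stages, then $Z_\eta$ is strongly HS in $V_\eta$.
\end{lemma}

\begin{proof}
Work in $V_\eta$, where each $Z_\xi$, $\xi<\eta$, is strongly HS by Lemma 2.1. Suppose $(z^i,U^i)_{i<\omega_1}$ is bad in $Z_\eta^n$, with each $U^i$ a product of basic open sets. If $\operatorname{cf}\eta\ne\omega_1$, uncountably many $U^i$ are preimages of open sets under a single $\pi_\xi$. Projecting gives a bad sequence in $Z_\xi^n$, which is impossible. So $\operatorname{cf}\eta=\omega_1$.

By applying the $\Delta$-system lemma and deleting the constant coordinates, we may assume that distinct tuples $z^i$ have no point in common. Let $\supp z^i$ be the union of the supports of the $z^i_k$. Thin out so that these finite sets have the same size, and so that for each $t$ their $t^{th}$ elements either are bounded below $\eta$ or converge to $\eta$. Then there is $\zeta\in[\sigma,\eta)$ such that, for each $\xi<\eta$, only countably many of the sets $\supp z^i$ meet $[\zeta,\xi)$. Thin out again so that the equivalence relation
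$$k\sim l\iff z^i_k\text{ and }z^i_l\text{ agree on }[\zeta,\eta)$$
does not depend on $i$.

The underlying set of $Z_\eta$ is in $V$. Fix a name for the resulting sequence and, in $V$, countable maximal antichains $\mathcal A_i\subset P_\eta$ deciding $z^i$. Choose strictly increasing sequences $\xi_m\in[\zeta,\eta)$ and $\delta_m<\omega_1$, in the order $\xi_0,\delta_0,\xi_1,\delta_1,\dots$, such that:
\begin{enumerate}
\item[(a)] $\supp z^i\cap[\zeta,\xi_m)=\emptyset$ for $i\ge\delta_m$;
\item[(b)] $\supp z^i\subset\xi_{m+1}$ and $\mathcal A_i\subset P_{\xi_{m+1}}$ for $i<\delta_m$;
\item[(c)] $\{\pi_{\xi_m}z^i:\delta_m\le i<\delta_{m+1}\}$ is dense in the subspace $\{\pi_{\xi_m}z^i:i\ge\delta_m\}$ of $Z^n_{\xi_m}$.
\end{enumerate}
Let $\xi=\sup_m\xi_m<\eta$, $\delta=\sup_m\delta_m$, $S=\{z^i:i<\delta\}$, and $y=\pi_\xi z^\delta$. By (b), $S\subset Z^n_\xi$ and $S\in V_\xi$.

\emph{Claim. If $a:n\to\xi$ is constant on each $\sim$-class, then the tuple $(y_k,a(k))_{k<n}$ from $Z_{\xi+1}^n$ is in the closure of $S$ in $Z_\eta^n$.}

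\emph{Proof of Claim.} By Theorem 3.3 and (3), it is enough to check the hypothesis of Lemma 2.2(b) at stage $\xi$. Let a neighborhood $U$ of $y$ in $Z^n_\xi$, a finite set $F$, and a finite $H\subset\Gamma_\xi$ be given. Since $\xi$ is a limit, for all large $m$ we have $H\subset\Gamma_{\xi_m}$, and $U$ contains the preimage of a neighborhood of $\pi_{\xi_m}y$. Also, for all large $m$, no $z^i$ with $\delta_m\le i<\delta$ has a coordinate in $F$. Fix such an $m$. By (c), some $z^i$ with $\delta_m\le i<\delta_{m+1}$ lies in $U$. If $a(k)\ne a(l)$ then $k\not\sim l$, so by (a) and (b) the points $z^i_k$ and $z^i_l$ differ somewhere in $[\xi_m,\xi)$. Members of $H$ do not change these entries, so none of them maps $z^i_k$ to $z^i_l$. This proves the claim.

For each $\sim$-class $J$, let
$$T_J=\{(y_k,b)_{k\in J}:b<\xi\}\subset Z_{\xi+1}^J.$$
The points $z^\delta_k$, $k\in J$, agree on $[\xi,\eta)$. By Lemma 2.2(b) and Theorem 3.3, $\pi_{\xi+1}(z^\delta\restriction J)$ is a full limit of $T_J$ in $Z_{\xi+1}$. By (3), $z^\delta\restriction J$ is in the closure of $T_J$ in $Z^J_\eta$. Hence $z^\delta$ is in the closure of $\prod_JT_J$, and by the Claim this product lies in the closure of $S$. But $U^\delta$ misses $S$, a contradiction.
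\end{proof}

\begin{proof}[Proof of Theorem 4.1]
In $V_\lambda$, give $X$ the topology it inherits from $Z_\lambda$. It is zero-dimensional and strongly HS by (1), and scattered of rank $\theta$ by (4).

Let $A,B\subset X$ be nonempty and similar, let $C\subset X$ be closed, and let $(A,B,C)$ be presented at stage $\xi$. By (4), $A$ and $B$ were similar at that stage. So some $f\in\Gamma_{\xi+1}$ maps $A$ onto $B$. By (1) and (2), $f\restriction A$ is a homeomorphism in the final topology.

Again by (4), $C=K\cap X$, where $K$ is the closure of $C$ in $Z_\xi$. By Lemma 2.2(a) and (2), $\pi_\xi^{-1}[K]$ is a zero-set in $Z_\lambda$, and its trace on $X$ is $C$. Thus every closed subset of $X$ is a zero-set, i.e., $X$ is perfectly normal.
\end{proof}

\begin{corollary}
In the model of Theorem 4.1:
\begin{enumerate}
\item[(a)] For every $\alpha<\cc$ there is a perfectly normal $\alpha$-Toronto space with countable levels.
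\item[(b)] For every uncountable cardinal $\kappa<\cc$ there is a non-discrete perfectly normal space of size $\kappa$ which is homeomorphic to all its subspaces of size $\kappa$.
\end{enumerate}
In particular, there is a perfectly normal Toronto space.
\end{corollary}

\begin{proof}
For (a), take $\theta=\alpha$, and if $\alpha$ is a successor delete all but one point of the last level. All subspaces of rank $\alpha$ are then similar. For (b), take $\theta=\kappa$. A subspace of size $\kappa$ has countable levels, so it has rank $\kappa$.
\end{proof}

\section{Toronto spaces under PFA}

We start with the basic structure of Toronto spaces. This is folklore (see \cite{B,GM}), but we include the short proof.

\begin{lemma}
Let $X$ be a non-discrete space of infinite size $\kappa$ which is homeomorphic to all its subspaces of size $\kappa$. Then the isolated points of $X$ form a dense set of size less than $\kappa$. If $\kappa=\omega_1$, then $X$ is hereditarily separable and scattered of rank $\omega_1$.
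\end{lemma}

\begin{proof}
Of two disjoint nonempty open sets, one, say $U$, has a complement of size $\kappa$. Any $x\in U$ is isolated in $\{x\}\cup(X\setminus U)$. So every subspace of size $\kappa$ has an isolated point. The set $I=L_0(X)$ is discrete, so $|I|<\kappa$. The open set $X\setminus\overline I$ has no isolated points, so it too has size less than $\kappa$. Thus $X\cong\overline I$, and the isolated points of $X$ are dense.

If $\kappa=\omega_1$, then by induction $X^{(\alpha)}$ is co-countable and $L_\alpha(X)$ is countable and nonempty, for each $\alpha<\omega_1$. So $X\cong X\setminus X^{(\omega_1)}$, which is scattered of rank $\omega_1$. Every subspace has a dense discrete subset, and this must be countable.
\end{proof}

Call a set \emph{large} in a space if both it and its complement are uncountable. Toronto spaces with a large open set are covered by the $S$-space theorem:

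\begin{lemma}
If some Toronto space has a large open set, then there is a regular hereditarily separable space which is not Lindel\"of.
\end{lemma}

\begin{proof}
Let $C$ be a large closed subset of the Toronto space $X$, and let $\alpha<\omega_1$. The countable set $K=C\setminus C^{(\alpha+1)}$ has a point on its $\alpha^{th}$ level. Choose $\beta<\omega_1$ with $K\cap X^{(\beta)}=\emptyset$, and let $Y=K\cup(X^{(\beta)}\setminus C)$. Then $K=Y\cap C=Y\setminus X^{(\beta)}$ is clopen in $Y$. Since $Y\cong X$, some point of $L_\alpha(X)$ has a countable clopen neighborhood.

So the union of the countable clopen subsets of $X$ is uncountable, and hence homeomorphic to $X$. It follows that $X$ itself is covered by the family $\mathcal C$ of its countable clopen sets. Their characteristic functions define a continuous map $X\to2^{\mathcal C}$. Its image is regular and hereditarily separable, and is covered by the open sets $\{y:y(D)=1\}$, $D\in\mathcal C$, with no countable subcover.
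\end{proof}

The other case is excluded by a result about arbitrary Hausdorff spaces. Its proof adapts Todor\v cevi\'c's forcing with elementary submodels as side conditions \cite[Chapter 8]{T}. In that forcing, regularity supplies neighborhoods with countable closure, and here there need be none. Instead we let each condition choose the neighborhoods, and carry extra points $y_k$ witnessing that their closures leave enough room.

\begin{theorem}[PFA]
Every uncountable Hausdorff space has a large open set.
\end{theorem}

\begin{proof}
Suppose $X$ is a counterexample. Then so is every uncountable subspace of $X$, and so is $X$ with any coarser Hausdorff topology. In particular $X$ has no uncountable discrete subspace.

Two disjoint open sets cannot both be co-countable, so all points but at most one have countable neighborhoods. Passing to a subspace, we may assume that $X=\omega_1$ and that initial segments are open. Coarsening the topology, we may also assume that $X$ has a base $\mathcal B$ consisting of $\omega_1$ countable sets. Being scattered with no uncountable discrete subspace, $X$ is hereditarily separable.

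By a \emph{model} we mean a countable $M\prec H(\omega_2)$ with $\mathcal B\in M$. Observe:
\begin{enumerate}
\item[($\dagger$)] If $M$ is a model, $Y\in M$ is an uncountable subset of $X$, and $W$ is an open set with $W\not\subset M$, then $W\cap Y\cap M\ne\emptyset$.
\end{enumerate}
Indeed, $M$ contains a countable dense subset $E$ of $Y$. The set $X\setminus\overline E$ is countable and belongs to $M$, so it is contained in $M$. Hence $W$ meets $E$, and $E\subset M$.

Let $P$, ordered by reverse inclusion, consist of the finite sets of quintuples which can be listed as $(M_k,y_k,N_k,x_k,U_k)$, $k<n$, so that:
\begin{enumerate}
\item[(a)] $M_k\in N_k$ are models, $y_k\in(X\cap N_k)\setminus M_k$, $x_k\in X\setminus N_k$, and $x_k\in U_k\in\mathcal B$;
\item[(b)] the $k^{th}$ quintuple belongs to $M_l$ for $k<l$;
\item[(c)] $y_k\notin\overline{U_l}$ for $k\le l$, and $x_k\notin U_l$ for $k<l$.
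\end{enumerate}
If $p\in P$ belongs to a model $M$, then $p$ can be extended by a quintuple beginning with $M$. Choose $y,N,x$ as in (a), and then use the Hausdorff property to find $U\ni x$ whose closure misses $y$ and the finitely many earlier points. Consequently, for each $\alpha<\omega_1$, the conditions having some $x_k>\alpha$ are dense. Note also that $x_l\notin U_k$ for $k<l$, because $U_k\subset M_l$. So a filter meeting these dense sets yields an uncountable discrete subspace of $X$. It remains to show that $P$ is proper.

Let $M^*\prec H(\chi)$ be countable, with $\chi$ large and $P,\mathcal B\in M^*$, and let $p\in P\cap M^*$. Put $M=M^*\cap H(\omega_2)$, and extend $p$ to $q$ by a quintuple beginning with $M$. We show that $q$ is $(M^*,P)$-generic. Let $D\in M^*$ be dense and let $r\le q$; we may assume that $r\in D$. List $r\setminus M$ in order as $(M_k,y_k,N_k,x_k,U_k)$, $k<n$, so that $M_0=M$. Put $t=(y_0,x_0,\dots,y_{n-1},x_{n-1})$.

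Let $T_{2n}\subset X^{2n}$ be the set of tuples obtained in this way from members of $D$ which consist of $r\cap M$ followed by $n$ further quintuples. Then $t\in T_{2n}\in M$. For $m<2n$ define, downwards,
$$T_m=\{s\in X^m:\{u:s^\frown u\in T_{m+1}\}\text{ is uncountable}\}.$$
All these sets are in $M$. The $m^{th}$ model in the list $M_0,N_0,M_1,N_1,\dots$, counting from $0$, contains $T_{m+1}$ and $t\restriction m$, but not $t(m)$. By downward induction, $t\restriction m\in T_m$ for all $m$. In particular $\emptyset\in T_0$.

By (c), the open set $W=X\setminus\bigcup_{k<n}\overline{U_k}$ contains $y_0$, and $y_0\notin M$. Applying ($\dagger$) $2n$ times, we find $s\in T_{2n}\cap M$ with all its coordinates in $W$. Take $r'\in D\cap M^*$ witnessing $s\in T_{2n}$. Then $r'\in M$, so $r'\cup r$ satisfies (b). It satisfies (c) because $r$ and $r'$ do, and the new points of $r'$ lie in $W$. Thus $r$ is compatible with $r'$, as required.
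\end{proof}

\begin{theorem}
$PFA$ implies that there is no Toronto space.
\end{theorem}

\begin{proof}
Under $PFA$ every regular hereditarily separable space is Lindel\"of \cite[Chapter 8]{T}. Apply Theorem 5.3 and Lemma 5.2.
\end{proof}

\section{Concluding remarks}

The bound $\theta<\cc$ in Theorem 4.1 cannot be improved in any model. The first $\cc$ levels of a hereditarily separable scattered space of rank at least $\cc$ form a space of size $\cc$. Its $2^\cc$ subspaces fall into at most $\cc$ similarity classes. Each subspace is separable, and so has at most $\cc^\omega=\cc$ homeomorphic copies there. Hence some two similar subspaces are not homeomorphic.

A similar count shows that, in the usual Cohen models, Corollary 4.4(b) finds every possible cardinality.

\begin{theorem}
Add $\lambda$ Cohen reals to a model of $GCH$, where $\lambda>\omega_1$ is regular. In the extension, the following are equivalent for an infinite cardinal $\kappa$:
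\begin{enumerate}
\item[(a)] Some non-discrete Hausdorff space of size $\kappa$ is homeomorphic to all its subspaces of size $\kappa$.
\item[(b)] There is a perfectly normal such space.
\item[(c)] $\omega<\kappa<\cc$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary 4.4, only (a)$\Rightarrow$(c) needs proof. By Lemma 5.1 the space has a dense set of size $\mu<\kappa$. Clearly $\mu$ is infinite, so $\kappa>\omega$. We have $\kappa\le2^{2^\mu}$, and counting embeddings of the space into itself gives $2^\kappa\le\kappa^\mu$.

Suppose $\kappa\ge\lambda$. In the extension $2^\mu=\max(\lambda,\mu^+)\le\kappa$, and $GCH$ holds from $\lambda$ on. So $\kappa$ is $2^\mu$ or its successor. In either case $\kappa^\mu=\kappa$, a contradiction.
\end{proof}

\noindent\textbf{Remark.} A Toronto space is separable and not Lindel\"of, so it cannot be paracompact. We do not know whether a Toronto space is consistent with the full $MA(\omega_1)$. Our examples are strong $S$-spaces, and by a theorem of Kunen \cite{Ku2} there are none of those under $MA(\omega_1)$.

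\end{document}
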